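# Majority is least stable at small noise: the sharp constant in Peres's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peres proved that every halfspace on the Boolean cube has noise sensitivity at most $(\sqrt{2/\pi}+o(1))\sqrt\delta$, and asked whether the constant can be lowered to $2/\pi$, the value for majority. We show that it can. Moreover, for every $\delta$ below an absolute constant, the supremum over all halfspaces in all dimensions is exactly $\frac2\pi\arcsin\sqrt\delta$. The proof also determines the optimal value in Yang's correlation distillation problem when most bits are erased. A separate argument gives the exact bound at $\delta=1/4$ and raises the lower bound on the level-$\le1$ Fourier weight of halfspaces to $5/9$.

## 1. Introduction

A *halfspace* is a function $f(x)=\operatorname{sgn}(a_0+\sum_j a_jx_j)$ on $\{-1,1\}^n$ whose affine form never vanishes on the cube. Its *noise sensitivity* $\mathrm{NS}_\delta(f)$ is the probability that $f$ changes when each bit of a uniform input is flipped independently with probability $\delta$. Put
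$$\Gamma(\delta)=\tfrac2\pi\arcsin\sqrt\delta .$$
By the central limit theorem, $\mathrm{NS}_\delta(\mathrm{Maj}_n)\to\Gamma(\delta)$.

### Previous results

Benjamini, Kalai and Schramm [1] proved $\mathrm{NS}_\delta(f)=O(\delta^{1/4})$ for halfspaces. Peres [11] obtained the best bound known to us,
$$\mathrm{NS}_\delta(f)\le\sqrt{2/\pi}\,\sqrt\delta+O(\delta^{3/2}).$$
He asked whether $\sqrt{2/\pi}$ can be replaced by $2/\pi$ [11, Remark 4]. O'Donnell's problem list [9] records this as the weak form of the "Majority Is Least Stable" conjecture.

The original conjecture, which compares $f$ with $\mathrm{Maj}_n$ for the same $n$, is false [4, 6]. Gopi [4] conjectured instead that $\mathrm{NS}_\delta(f)\le\Gamma(\delta)$ for all $\delta\le1/2$. This would imply the conjecture of [1] that
$$W^{\le1}(f):=\sum_{|I|\le1}\hat f(I)^2\ge 2/\pi .$$
The known lower bounds are $1/2$ (Gotsman and Linial), $1/2+c$ (De, Diakonikolas and Servedio [2]) and $0.55100929$ (Fang and Wang [3]).

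A second problem, due to Yang (see [9]), concerns erasures. Let $z_1,\dots,z_n$ be independent, equal to $\pm1$ with probability $p/2$ each and to $0$ otherwise. Identify $f$ with its multilinear extension. The problem is to maximize
$$\Phi_p(f)=\mathbb E|f(z)|$$
over unbiased Boolean $f$. Dictators are optimal for $p\ge1/2$ [10]. For $p<1/2$, Mossel showed that majority is asymptotically optimal among functions with vanishing influences (see [9]). For fixed $n$, majority need not be optimal [5]. Kamath, Kumar and Manurangsi [7] nearly determine, for each $n$, when $\mathrm{Maj}_n$ is extremal in the two problems.

### New results

**Theorem 1.** There is an absolute constant $p_0>0$ such that the following hold for all $0<p\le p_0$ and all $n$.

1. Every $f:\{-1,1\}^n\to[-1,1]$ with $\mathbb Ef=0$ satisfies $\Phi_p(f)<\Gamma(p)$.
2. Every halfspace satisfies $\mathrm{NS}_p(f)<\Gamma(p)$.

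Majority shows that neither bound can be lowered uniformly in $n$.

Since $\Gamma(\delta)=\frac2\pi\sqrt\delta+O(\delta^{3/2})$, this answers Peres's question. It also proves Gopi's conjecture on an interval that does not depend on $n$. (Peres treats ties as a third value, with nonzero weights and $n\to\infty$. Ties then have probability $O(n^{-1/2})$, so his formulation is covered.)

**Theorem 2.** Every halfspace satisfies $\mathrm{NS}_{1/4}(f)\le\Gamma(1/4)=1/3$ and $W^{\le1}(f)\ge5/9$.

We do not compute $p_0$. Gopi's conjecture at the remaining noise rates, and the bound $W^{\le1}\ge2/\pi$, remain open.

### The idea

Peres treats the flipped voters as a bloc and bounds the Banzhaf power of that bloc. In their work on liquid democracy, Zhang and Grossi [12] assign Banzhaf power also to the *delegators* behind a bloc. A delegator's vote counts only when her link to the bloc's representative is present in a random coalition.

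Our construction resembles theirs, although we use no theorem from [12]. Each link is present with probability $p$, so each delegator has power at most $p$, however unequal the original weights are. We then compare $f$ with the halfspace whose weights are the delegators' powers. For a near-optimal $f$, these weights are automatically well spread.

Throughout, $C,c>0$ and the constants in $O(\cdot)$ are absolute, and $\|\cdot\|$ is the Euclidean or $L^2$ norm. We write
$$\alpha=\sqrt{2/\pi},\qquad r=\sqrt p,\qquad \operatorname{sgn}0=0,\qquad x^I=\prod_{j\in I}x_j .$$

## 2. Delegating to a random bloc

Let $x$ be uniform, let $A\subseteq[n]$ contain each index independently with probability $p$, and put $z_j=x_j1_{\{j\in A\}}$. Then $f(z)=\mathbb E[f(x)\mid z]$.

**Lemma 3.** For every halfspace $f$ there is an odd halfspace $F$ such that $W^{\le1}(F)=W^{\le1}(f)$ and, for all $p\le1/2$,
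$$\mathrm{NS}_p(f)\le \mathrm{NS}_p(F)=\Phi_p(F).$$

*Proof.* Let
$$F(x_0,x)=\operatorname{sgn}\Big(\sum_{j=0}^na_jx_j\Big)=x_0f(x_0x)=\sum_I\hat f(I)\,x_0^{|I|+1}x^I .$$
This raises each even degree by one and preserves the odd degrees. So $W^{\le1}$ is unchanged, and $\mathrm{NS}_p(f)=\frac12\sum_I(1-(1-2p)^{|I|})\hat f(I)^2$ cannot decrease.

Now sample $A$ from $\{0,\dots,n\}$, and put $Y=\sum_{j\in A}a_jx_j$ and $X=\sum_{j\notin A}a_jx_j$. Flipping $A$ changes $F$ exactly when $|X|<|Y|$. Given $z$, the variable $X$ is symmetric, so
$$F(z)=\operatorname{sgn}(Y)\,\mathbb P(|X|<|Y|\mid z).$$
Take absolute values and expectations. ∎

It therefore suffices to prove part 1 of Theorem 1. Fix $f$ as in that statement, and choose $h(z)\in[-1,1]$ with $h(z)f(z)=|f(z)|$. Put $y=z/r$. The monomials $y^I$ are orthonormal, so the numbers $\hat h(I)=\mathbb E[hy^I]$ satisfy $\sum_I\hat h(I)^2\le1$. Also
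$$\Phi_p(f)=\sum_Ir^{|I|}\hat f(I)\hat h(I).\tag{1}$$
Define the *delegative power* of $j$ by
$$d_j=\mathbb E[hz_j]=r\,\hat h(\{j\}),\qquad\text{so that}\qquad |d_j|\le p.\tag{2}$$
For a halfspace with $a_0=0$ and positive weights, one can take $h=\operatorname{sgn}Y$. Then $d_j$ is the probability that $j$ is linked to the bloc and swings its vote, with ties counted as half.

## 3. Estimates for weighted sums

We treat $x$ and $y$ together. For $q\in(0,1]$, let $\xi_1,\dots,\xi_n$ be independent, equal to $\pm q^{-1/2}$ with probability $q/2$ each and to $0$ otherwise. Thus $q=1$ gives $x$ and $q=p$ gives $y$. Fix a unit vector $w$ and set
$$S=\sum_jw_j\xi_j,\qquad \kappa=\sum_jw_j^4,\qquad K=\kappa/q,\qquad L=(2K)^{-1/2}.$$
We write $S_x$ and $S_y$ when the two cases must be distinguished.

Put $\theta_j=tw_j$, $\varphi_j(t)=\mathbb E\cos(\theta_j\xi_j)$ and $\varphi(t)=\prod_j\varphi_j(t)=\mathbb Ee^{itS}$. Since $\mathbb E\xi_j^2=1$ and $\mathbb E\xi_j^4=1/q\ge1$, for all real $t$ we have
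$$\varphi_j=1-\theta_j^2/2+O(\theta_j^4/q),\qquad \mathbb E[\xi_j\sin(\theta_j\xi_j)]=\theta_j+O(|\theta_j|^3/q).\tag{3}$$
Also $0\le1-\varphi_j\le\theta_j^2/2$ and $|\mathbb E[\xi_j\sin(\theta_j\xi_j)]|\le|\theta_j|$.

Let $J=\{j:w_j^2/q\le2K\}$. Markov's inequality gives $\sum_{j\in J}w_j^2\ge1/2$. For $j\in J$ and $|t|\le L$ we have $|\theta_j\xi_j|\le1$, and
$$|\theta_j|\le1,\qquad 0\le\varphi_j\le1-\theta_j^2/3.\tag{4}$$
Consequently,
$$\prod_j\frac{1+|\varphi_j(t)|}2\le e^{-t^2/12}\qquad(|t|\le L).\tag{5}$$
We will repeatedly use the telescoping bound
$$\Big|\prod_jP_j-\prod_jQ_j\Big|\le\sum_j|P_j-Q_j|\prod_{k\ne j}\max(|P_k|,|Q_k|).\tag{6}$$
As in Haagerup's proof of the Khintchine inequality, we also use
$$|s|=\frac2\pi\int_0^\infty\frac{1-\cos ts}{t^2}\,dt.\tag{7}$$

**Lemma 4.** We have $\int_0^\infty|\varphi(t)-e^{-t^2/2}|\,t^{-2}\,dt\le CK$. In particular, $\big|\mathbb E|S|-\alpha\big|\le CK$.

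*Proof.* For $0\le t\le L$, estimates (3), (4) and (6) give $|\varphi(t)-e^{-t^2/2}|\le CKt^4e^{-t^2/6}$. This range contributes $O(K)$. On $[L,\infty)$ the Gaussian term contributes $O(L^{-2})=O(K)$.

It remains to bound the contribution of $|\varphi|$ on $[L,\infty)$. The function $\psi=\prod_j(1+\varphi_j^2)/2$ dominates $|\varphi|$ and is the characteristic function of some random variable $V$. The function $\Lambda(t)=(1-|t|/L)_+$ has Fourier transform $\hat\Lambda\ge0$. So for every $s$,
$$\int\psi(t)\Lambda(t-s)\,dt=\mathbb E[e^{isV}\hat\Lambda(V)]\le\mathbb E\hat\Lambda(V)=\int\psi\Lambda\le C,$$
where the last step uses (5). Hence $|\varphi|$ has integral $O(1)$ on every interval of length $L$. Its contribution is at most $\sum_{k\ge1}C(kL)^{-2}=O(K)$.

The second claim follows from (7). ∎

Sparse sums satisfy a one-sided bound.

**Lemma 5.** If $q=p\le1/50$, then
$$\varphi(t)\ge\exp\Big(-\frac{t^2}2+\frac1{50}\sum_j\min\big(\theta_j^4/p,\ \theta_j^2\big)\Big).$$
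In particular, $\mathbb E|S_y|\le\alpha$ for every unit vector $w$.

*Proof.* Put $u=\theta_j/r$, $v=1-\cos u$ and $M=\min(u^4,u^2)$. Then $v^2\le M$. Also $u^2/2-v\ge M/25$. This follows from Taylor's formula when $|u|\le1$, and from $v/u^2\le1-\cos1<0.46$ when $|u|\ge1$. Therefore
$$\log\varphi_j=\log(1-pv)\ge-pv-p^2v^2\ge-\theta_j^2/2+pM/50 .$$
Sum over $j$. The second claim follows from (7). ∎

## 4. The answer to Peres's question

Let $p\le1/50$. Take $w=d/\|d\|$, or any unit vector if $d=0$, and put
$$\lambda_f=\mathbb E[fS_x],\qquad\lambda_h=\mathbb E[hS_y]=\|d\|/r .$$
Then $\hat h(\{j\})=\lambda_hw_j$ and $|\lambda_f|\le1$. Lemma 5 gives $0\le\lambda_h\le\alpha$. By (1) and Cauchy–Schwarz,
$$\Phi_p(f)\le r\lambda_f\lambda_h+r^2,\tag{8}$$
and $r^2$ may be replaced by $r^3$ if $f$ is odd. Finally, (2) gives
$$\lambda_h\ge\tfrac12\quad\Longrightarrow\quad\max_j|w_j|\le2r\quad\text{and}\quad\kappa\le4p.\tag{9}$$

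If $\lambda_h<1/2$, then $\lambda_f\lambda_h<1/2<2/\pi$. Otherwise, Lemma 4 and (9) give $\lambda_f\le\mathbb E|S_x|\le\alpha+Cp$. In both cases $\lambda_f\lambda_h\le2/\pi+Cp$. By Lemma 3, every halfspace satisfies
$$\mathrm{NS}_p(f)\le\frac2\pi\sqrt p+Cp^{3/2}.$$
This already answers Peres's question. The next two sections prove the exact bound.

## 5. Rigidity near a halfspace

Return to a general $q$ and a general unit vector $w$. For $\lambda>0$, let $T_\lambda$ be the tensor power of the one-coordinate operator $g\mapsto\lambda g+(1-\lambda)\mathbb Eg$. These operators are self-adjoint and satisfy $T_\lambda T_\mu=T_{\lambda\mu}$ and $T_\lambda\xi^I=\lambda^{|I|}\xi^I$.

Define a multilinear model of $\operatorname{sgn}S$ by
$$b_t=e^{-t^2/2}\prod_j(1+itw_j\xi_j),\qquad \sigma=\frac2\pi\int_0^\infty\operatorname{Im}b_t\,\frac{dt}t=\sum_I\sigma_I\xi^I.$$
Here $\sigma_I=\alpha_{|I|}w^I$, with $\alpha_{2k}=0$ and $\alpha_{2k+1}=(-1)^k(2k-1)!!\,\alpha$. These coefficients do not depend on $q$.

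The arcsine series gives $\sum_k\alpha_k^2s^k/k!=\frac2\pi\arcsin s$ for $0\le s\le1$. The number $k!\sum_{|I|=k}(w^I)^2$ is the probability that $k$ independent samples from the distribution $(w_j^2)$ are distinct. It is therefore at least $1-\binom k2\kappa$. Hence, for $r\le1/2$,
$$\sum_Ir^{|I|}\sigma_I^2\ge\Gamma(p)-Cr^3\kappa.\tag{10}$$

**Lemma 6.** Let $\Delta_t=e^{itS}-b_t$. Then:

- (a) $\|T_{1/2}\Delta_t\|\le C\sqrt K\,t^2e^{-t^2/16}$ for $|t|\le L$.
- (b) $\|T_2\Delta_t\|\le C\sqrt K\,t^2e^{3t^2/2}$ for all real $t$.
- (c) $|\mathbb E[\Delta_t\sigma]|\le CK|t|^3e^{t^2}$ for all real $t$.

*Proof.* For $\lambda\in\{1/2,2\}$, independence gives
$$\|T_\lambda\Delta_t\|^2=\prod_jA_j-2\prod_jB_j+\prod_jA_j',$$
where
$$A_j=\varphi_j^2+\lambda^2(1-\varphi_j^2),\qquad A_j'=e^{-\theta_j^2}(1+\lambda^2\theta_j^2),$$
$$B_j=e^{-\theta_j^2/2}\big(\varphi_j+\lambda^2\theta_j\,\mathbb E[\xi_j\sin(\theta_j\xi_j)]\big).$$
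Each of these three numbers equals $1-(1-\lambda^2)\theta_j^2+O(\theta_j^4/q)$. For $|\theta_j|\le1$ this follows from (3), and for $|\theta_j|>1$ all three are bounded. Cauchy–Schwarz gives $|B_j|\le\sqrt{A_jA_j'}$.

For $\lambda=2$, all three have modulus at most $e^{3\theta_j^2}$. For $\lambda=1/2$, they have modulus at most $1$. When also $j\in J$ and $|t|\le L$, (4) improves this to $e^{-\theta_j^2/4}$. Now (6) gives (a) and (b).

For (c), write $\mathbb E[\Delta_tb_u]=e^{-u^2/2}H(u)$, where
$$H(u)=\prod_j\big(\varphi_j-uw_j\mathbb E[\xi_j\sin(\theta_j\xi_j)]\big)-\prod_je^{-\theta_j^2/2}(1-uw_j\theta_j).$$
For complex $u$, the $j$th factor of each product has modulus at most $e^{|tu|w_j^2}$. By (3) and (6),
$$|H(u)|\le CK(t^4+|t|^3|u|)\,e^{|tu|}.\tag{11}$$
Moreover,
$$\mathbb E[\Delta_t\sigma]=\frac1{\pi i}\int_0^\infty e^{-u^2/2}\,\frac{H(u)-H(-u)}u\,du .$$
The quotient is a polynomial in $u$. For $u\le1$, bound it by its maximum on the unit circle, using (11). For $u\ge1$, apply (11) directly. Integrating gives (c). ∎

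Put $m(s)=\min(|s|,1)$. For a function $g(\xi)\in[-1,1]$, define
$$D(g)=\mathbb E\big[|g-\operatorname{sgn}S|\,m(S)\big].$$

**Lemma 7.** $\|T_{1/2}(g-\sigma)\|^2\le C(D(g)+K)$.

*Proof.* **Step 1: anticoncentration.** Obtain $\xi'$ from $\xi$ by resampling each coordinate independently with probability $1/2$. The pair $(\xi,\xi')$ is exchangeable. Given $\xi'$, the characteristic function of $S=S(\xi)$ has modulus at most the product in (5).

Esseen's concentration inequality states that, for any real random variable $V$,
$$\sup_s\mathbb P(|V-s|\le1/L)\le\frac CL\int_{-L}^L|\mathbb Ee^{itV}|\,dt .$$
Covering $[-v,v]$ by intervals of length $2/L$, we obtain
$$\mathbb P(|S|\le v\mid\xi')\le C(v+\sqrt K)\qquad(v\ge0).\tag{12}$$
By averaging, the same bound holds unconditionally.

**Step 2: an inequality for bounded functions.** We claim that every real function $U(\xi)$ with $|U|\le2$ satisfies
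$$\|T_{1/2}U\|^2\le C\big(\mathbb E[|U|m(S)]+K\big).\tag{13}$$
Let $Q=T_{1/2}U$. Then $|Q|\le2$ and $\|Q\|^2=\mathbb E[U(\xi)Q(\xi')]$. For any $M\ge2$ we have the pointwise bound
$$|U(\xi)Q(\xi')|\le M|U(\xi)|m(S)+2|Q(\xi')|\,1_{\{|S|\le|Q(\xi')|/M\}}.$$
Indeed, the first term suffices unless $m(S)<|Q(\xi')|/M\le1$, and in that case the indicator equals $1$. By (12), for an absolute constant $C_0$,
$$\|Q\|^2\le M\,\mathbb E[|U|m(S)]+\frac{C_0}M\|Q\|^2+C_0\sqrt K\,\|Q\| .$$
Take $M=\max(2,2C_0)$ and use $C_0\sqrt K\|Q\|\le\|Q\|^2/4+C_0^2K$. This proves (13).

**Step 3: smoothing the sign.** Let $Z$ be independent of $\xi$, with density proportional to $(\sin(s/4)/s)^4$. Then $\mathbb EZ^2<\infty$. Its characteristic function $\chi$ is real, vanishes outside $[-1,1]$, and satisfies $|1-\chi(t)|\le C|t|$. Put
$$\ell(s)=\mathbb E\operatorname{sgn}(s+Z/L)=\frac2\pi\int_0^\infty\chi(t/L)\sin(ts)\,\frac{dt}t .$$
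Since $|\ell(s)-\operatorname{sgn}s|\le\mathbb P(|Z|\ge L|s|)$, (12) gives
$$D(\ell(S))\le\mathbb E\big[(|Z|/L)\,1_{\{|S|\le|Z|/L\}}\big]\le CK .$$
Applying (13) to $U=g-\ell(S)$ yields $\|T_{1/2}(g-\ell(S))\|^2\le C(D(g)+K)$.

Finally,
$$\ell(S)-\sigma=\frac2\pi\int_0^\infty\operatorname{Im}\big[\chi(t/L)\Delta_t-(1-\chi(t/L))b_t\big]\frac{dt}t .$$
Lemma 6(a) and the bound $\|T_{1/2}b_t\|\le e^{-3t^2/8}$ give $\|T_{1/2}(\ell(S)-\sigma)\|\le C\sqrt K$. The triangle inequality completes the proof. ∎

Let $\beta=r/\sqrt{1-r^2}$ and
$$\gamma(s)=\alpha\int_0^{\beta s}e^{-u^2/2}\,du=\frac2\pi\int_0^\infty e^{-(1-r^2)t^2/2}\sin(rts)\,\frac{dt}t .$$
From now on, $r$ is smaller than a suitable absolute constant, and in particular $r\le1/8$.

**Lemma 8.** For $|g|\le1$,
$$\mathbb E[g\,T_r\sigma]\le\mathbb E|\gamma(S)|-crD(g)+Cr^2K .$$

*Proof.* Since $T_rb_t=e^{-(1-r^2)t^2/2}b_{rt}$,
$$R:=\gamma(S)-T_r\sigma=\frac2\pi\int_0^\infty e^{-(1-r^2)t^2/2}\operatorname{Im}\Delta_{rt}\,\frac{dt}t .$$
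Lemma 6(b) and (c) give $\|T_2R\|\le Cr^2\sqrt K$ and $|\mathbb E[R\sigma]|\le Cr^3K$. By Lemma 7,
$$|\mathbb E[Rg]|\le|\mathbb E[R\sigma]|+\|T_2R\|\,\|T_{1/2}(g-\sigma)\|\le Cr^2(D(g)+K).$$
On the other hand, $\gamma(s)$ has the sign of $s$, and $|\gamma(s)|\ge cr\,m(s)$. Therefore
$$\mathbb E[g\gamma(S)]=\mathbb E|\gamma(S)|-\mathbb E\big[|g-\operatorname{sgn}S|\,|\gamma(S)|\big]\le\mathbb E|\gamma(S)|-crD(g).$$
Combine the two bounds. For small $r$, the term $Cr^2D(g)$ is absorbed into $-crD(g)$. ∎

The next lemma shows that the gain from sparsity exceeds the possible loss on the cube by a factor of order $1/p$.

**Lemma 9.** We have $\mathbb E|\gamma(S_x)|\le\Gamma(p)+Cr\kappa$. If $\max_j|w_j|\le2r$, then also
$$\mathbb E|\gamma(S_y)|\le\Gamma(p)-cr\kappa/p .$$

*Proof.* For independent standard Gaussians $G$ and $G'$,
$$\mathbb E|\gamma(G)|=\mathbb P(|G'|<\beta|G|)=\tfrac2\pi\arctan\beta=\Gamma(p).$$
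We have $|\gamma(s)|=\int_0^\infty\min(|s|,v)\,(-\gamma''(v))\,dv$. Also, (7) implies
$$\min(|s|,v)=\frac2\pi\int_0^\infty(1-\cos ts)(1-\cos tv)\,\frac{dt}{t^2}.$$
All the integrands are nonnegative, so Tonelli's theorem applies to both $S$ and $G$. Subtracting the results gives
$$\mathbb E|\gamma(S)|-\Gamma(p)=\int_0^\infty\big(e^{-t^2/2}-\varphi(t)\big)\,\omega(t)\,\frac{dt}{t^2},\tag{14}$$
where
$$\omega(t)=\frac{2\alpha\beta}\pi\int_0^\infty\big(1-\cos(tu/\beta)\big)\,ue^{-u^2/2}\,du .$$
Clearly $0\le\omega\le Cr$, so Lemma 4 gives the first claim.

For small $r$, the Riemann–Lebesgue lemma gives $\omega(t)\ge cr$ for all $t\ge1$. For $S=S_y$, Lemma 5 shows that the integrand in (14) is nonpositive everywhere. If $t\ge1$ and $w_j^2\le4p$, then $\min(\theta_j^4/p,\theta_j^2)\ge w_j^4/(4p)$. Lemma 5 therefore gives $\varphi(t)-e^{-t^2/2}\ge c\kappa/p$ on $[1,2]$. This proves the second claim. ∎

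## 6. Proof of Theorem 1

Suppose that $r$ is small and $\Phi_p(f)\ge\Gamma(p)$. Take $w$, $\lambda_f$ and $\lambda_h$ as in Section 4. Since $\Gamma(p)\ge\alpha^2r$, (8) gives $\lambda_f\lambda_h\ge\alpha^2-r$. As $|\lambda_f|\le1$ and $0\le\lambda_h\le\alpha$, we obtain
$$\lambda_h\ge\tfrac12,\qquad\lambda_f\ge\alpha-r/\alpha .$$
By (9), $\max_j|w_j|\le2r$ and $\kappa\le4p$.

Let $D_f=D(f)$, computed with $\xi=x$, and $D_h=D(h)$, computed with $\xi=y$. Put
$$\eta=D_f+D_h+\kappa/p>0 .$$
Write $\hat f(I)=\sigma_I+u_I$ and $\hat h(I)=\sigma_I+v_I$. Then (1) becomes
$$\Phi_p(f)=\mathbb E_x[f\,T_r\sigma]+\mathbb E_y[h\,T_r\sigma]-\sum_Ir^{|I|}\sigma_I^2+\sum_Ir^{|I|}u_Iv_I .\tag{15}$$

**The first three terms.** Apply Lemmas 8 and 9 in each space, then use (10) and $\kappa\le r^2\eta$. These terms sum to at most
$$\Gamma(p)-cr\eta+Cr^2\eta.\tag{16}$$

**The last term, for $|I|\ne1$.** Lemma 7 and Bessel's inequality give
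$$\sum_I4^{-|I|}u_I^2\le C\eta,\qquad\sum_I4^{-|I|}v_I^2\le C\eta.\tag{17}$$
Since $\mathbb Ef=0$, we have $u_\emptyset=0$. By Cauchy–Schwarz and (17), the sets with $|I|\ge2$ contribute at most $C(4r)^2\eta$.

**The last term, for $|I|=1$.** Our choice of $w$ gives $v_{\{j\}}=(\lambda_h-\alpha)w_j$. So the singletons contribute exactly
$$r(\lambda_f-\alpha)(\lambda_h-\alpha).$$
By (17), $|\lambda_h-\alpha|\le C\sqrt\eta$.

To bound the other factor, note that
$$\mathbb E|S_x|-\lambda_f=\mathbb E\big[|f-\operatorname{sgn}S_x|\,|S_x|\big].\tag{18}$$
By Lemma 4, the left side is at most $C\kappa+r/\alpha$. Hence $D_f+\kappa\le Cr$.

Next, write $|S_x|=m(S_x)\max(1,|S_x|)$ and apply Hölder's inequality with exponents $3/2$ and $3$. Since $|f-\operatorname{sgn}S_x|\,m(S_x)\le2$ and $\mathbb ES_x^4\le3$, the right side of (18) is at most $CD_f^{2/3}$. Using Lemma 4 again,
$$|\lambda_f-\alpha|\le C(D_f+\kappa)^{2/3}\le Cr^{1/6}\sqrt\eta .$$
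The singletons therefore contribute at most $Cr^{7/6}\eta$.

**Conclusion.** Substituting these bounds and (16) into (15) gives
$$\Phi_p(f)\le\Gamma(p)-r\eta\,(c-Cr^{1/6}).$$
For $r$ below an absolute constant, the right side is less than $\Gamma(p)$, a contradiction. This proves part 1, and Lemma 3 gives part 2. Both bounds are sharp because, along odd $n$,
$$\Phi_p(\mathrm{Maj}_n)=\mathrm{NS}_p(\mathrm{Maj}_n)\to\Gamma(p).\qquad∎$$

## 7. Proof of Theorem 2

We first show that $\Phi_{1/4}(f)\le1/3$ for every odd $f:\{-1,1\}^n\to[-1,1]$.

Let $B$ be a uniform subset of $[n]$, and let $x,x'$ be uniform inputs, all three independent. Put $z_j=(x_j-x_j')/2$ for $j\in B$ and $z_j=0$ otherwise. Then $z$ has the erasure distribution with $p=1/4$.

Let $f_B(x)=\mathbb E[f\mid x_B]$. Given $(B,z)$, the input $x$ is uniform subject to agreeing with $z$ on the support of $z$. The same holds for $x'$ with $-z$ in place of $z$. Since $f$ is odd,
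$$f(z)=\tfrac12\,\mathbb E[f_B(x)-f_B(x')\mid B,z].$$
Define $R_B(x)=\mathbb E_{x'}\operatorname{sgn}(f_B(x)-f_B(x'))$, which depends only on $x_B$. Jensen's inequality and the symmetry between $x$ and $x'$ give
$$\Phi_{1/4}(f)\le\tfrac12\mathbb E|f_B(x)-f_B(x')|=\mathbb E[f_BR_B]=\mathbb E[fR_B].$$
Since $B$ and its complement have the same law,
$$\Phi_{1/4}(f)\le\tfrac12\mathbb E\big[f\,(R_B+R_{B^c})\big]\le\tfrac12\mathbb E|R_B+R_{B^c}| .$$

Fix $B$. When $f_B(x)=s$, use fresh randomness to draw $U$ uniformly from the interval
$$\big[\,2\mathbb P(f_B<s)-1,\ \ 2\mathbb P(f_B\le s)-1\,\big].$$
Then $U$ is uniform on $[-1,1]$ and $\mathbb E[U\mid x]=R_B(x)$. Define $U'$ from $B^c$ in the same way. The variables $U$ and $U'$ are independent, because they use disjoint coordinates. By Jensen's inequality,
$$\Phi_{1/4}(f)\le\tfrac12\mathbb E|U+U'|=\tfrac13 .$$
Lemma 3 now gives $\mathrm{NS}_{1/4}\le1/3$ for every halfspace.

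Finally, given a halfspace $f$, take $F$ from Lemma 3 and put $W=W^{\le1}(F)=W^{\le1}(f)$. Since $F$ has only odd Fourier levels,
$$\frac13\le1-2\,\mathrm{NS}_{1/4}(F)=\sum_I2^{-|I|}\hat F(I)^2\le\frac W2+\frac{1-W}8 .$$
Thus $W\ge5/9$. ∎
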